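\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks,linkcolor=black,urlcolor=black,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ff}{\mathbb{F}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ave}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\tree}{\mathbb{T}}
\newcommand{\ee}{\varepsilon}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\calp}{\mathcal{P}}
\newcommand{\calq}{\mathcal{Q}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\val}{val}
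\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\lev}{lev}

\begin{document}

\title[A three-query quasi-random PCP]{A three-query quasi-random PCP and the hardness of sparse tensor regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 \textit{Mathematics Subject Classification}: 68Q17, 05C65, 68R05.}
\thanks{\textit{Key words}: sparse tensors, algorithmic regularity lemma, quasirandom hypergraphs, hardness of approximation.}

\begin{abstract}
We prove that MAX-3XOR cannot be approximated better than by a random assignment even when the hypergraph of constraints is quasirandom, unless NP has randomized subexponential-time algorithms. This yields a version of Khot's quasi-random PCP with three queries. Under the same assumption, it follows that the algorithmic regularity lemma for $L_p$ regular sparse matrices fails for tensors of every order $k\ge 3$ when regularity is measured on boxes.
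\end{abstract}

\maketitle


\section{Introduction}

\subsection{Overview}

H\aa stad \cite{Ha} showed that it is NP-hard to satisfy a $1/2+\ee$ fraction of an almost satisfiable system of linear equations modulo $2$ with three variables each. Dense instances of MAX-CSP, by contrast, have approximation schemes, which Frieze and Kannan \cite{FK} derived from an algorithmic regularity lemma.

For constraints on two variables, pseudorandomness can take the place of density. Coja-Oghlan, Cooper and Frieze \cite{CCF} proved an algorithmic regularity lemma for sparse matrices with no large dense rectangle, and Karageorgos and Brazitikos \cite{KB} extended it to the $L_p$ regular matrices of Borgs, Chayes, Cohn and Zhao \cite{BCCZ}. Both papers also treat tensors of order $k\ge 3$, but they impose their hypothesis on a flattening of the tensor into a matrix. For a tensor on $\{1,\dots,N\}^k$ this forces $\Omega(N^{\lceil k/2\rceil})$ nonzero entries. Later algorithms assume splittability \cite{AJT,JST} or an efficient certificate of expansion \cite{AMX}.

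We ask whether the direct analogue of the hypothesis for matrices, which concerns only the density of large boxes, is sufficient. We show that it is not, already for $k=3$: H\aa stad's bound persists on hypergraphs in which every box contains almost exactly the expected number of edges.

\subsubsection{ \ }

We write $[N]=\{1,\dots,N\}$ and $\ff=\ff_2$. Vector spaces are over $\ff$ and have finite dimension. Integrals, $L_p$ norms and random choices on a finite set refer to the uniform probability measure, unless another one is specified.

A \emph{tensor of order $k$} is a function $F\colon [N]^k\to\rr$. A \emph{box} is a set $S_1\times\dots\times S_k\subseteq [N]^k$, and a \emph{cut tensor} is a real multiple of the indicator function of a box. The \emph{cut norm} $\|F\|_\square$ is the maximum of $|\sum_{x\in S}F(x)|$ over all boxes $S$. Thus a $\{0,1\}$ tensor has $\|F\|_\square$ ones and density $\|F\|_{L_1}$. For a partition $\calp$ of $[N]^k$, the tensor $\ave(F\,|\,\cala_\calp)$ is obtained by averaging $F$ on each cell.

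A \emph{3XOR instance} $\Psi$ is a nonempty $3$-uniform hypergraph on $[N]$ with an equation $x_i+x_j+x_l=b_e$ over $\ff$ for each edge $e=\{i,j,l\}$. The largest fraction of equations that can be satisfied is denoted by $\val(\Psi)$. For $c\in\{0,1\}$ we set
\[ F^c_\Psi(i,j,l)=\begin{cases} (-1)^{c\,b_e} & \text{if } e=\{i,j,l\} \text{ is an edge},\\ 0 & \text{otherwise}.\end{cases} \]
So $F^0_\Psi$ is the adjacency tensor of the hypergraph and $F^1_\Psi$ is its signed version.

\subsubsection{ \ }

We use two notions of pseudorandomness.

\begin{defn} \label{d:reg}
Let $F\colon [N]^k\to\{0,1\}$.
\begin{enumerate}
\item[(a)] $F$ is \emph{$(C,\eta,p)$-box-regular} if\, $\|\ave(F\,|\,\cala_\calp)\|_{L_p}\le C\|F\|_{L_1}$ for every partition $\calp$ of $[N]^k$ into boxes whose sides all have at least $\eta N$ elements.
\item[(b)] $F$ is \emph{$\ee$-quasirandom} if\, $\big\|F-\|F\|_{L_1}\big\|_\square\le \ee\|F\|_\square$.
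\end{enumerate}
A hypergraph is $\ee$-quasirandom if its adjacency tensor is.
\end{defn}

For $k=2$, part (a) is the $L_p$ regularity of \cite{BCCZ,KB}. Part (b) is stronger: an $\ee$-quasirandom tensor is $(1+\ee\eta^{-k},\eta,\infty)$-box-regular for every $\eta$.

Our hardness results rest on the assumption used by Khot in \cite{Kh},
\begin{equation} \label{hyp}
\mathrm{NP}\not\subseteq \bigcap_{\gamma>0}\mathrm{BPTIME}\big(2^{n^\gamma}\big),
\end{equation}
which follows from the randomized Exponential Time Hypothesis. We call an algorithm \emph{efficient} if it runs in time $2^{(\log N)^{O(1)}}$; it may be randomized, with error probability at most $1/3$.

\subsection{The main result}

A \emph{quadratic system} in $n$ variables is a set $\calq$ of at most $(n+1)^2$ polynomials of degree at most $2$ on $\ff^n$. A \emph{solution} is a common zero.

\begin{thm} \label{t:main}
Let $0<\ee,\gamma<1$ and $1\le\alpha<3$ be rational. There is a randomized algorithm with running time $2^{O(n^\gamma)}$ which receives
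\begin{itemize}
\item[$\mathtt{INP}$:] a quadratic system $\calq$ in $n$ variables with at most one solution,
\end{itemize}
and with probability at least $0.9$ returns
\begin{itemize}
\item[$\mathtt{OUT}$:] a 3XOR instance $\Psi$ with $N$ variables and $\Theta_\ee(N^\alpha)$ equations such that
\begin{enumerate}
\item[(i)] the hypergraph of $\Psi$ is $\ee$-quasirandom;
\item[(ii)] if $\calq$ has a solution, then $\val(\Psi)\ge 1-\ee$;
\item[(iii)] if $\calq$ has no solution, then $\val(\Psi)\le \frac12+\ee$ and $\|F^1_\Psi\|_\square\le\ee\|F^0_\Psi\|_\square$.
\end{enumerate}
\end{itemize}
\end{thm}

The new feature is (i), which holds whether or not $\calq$ has a solution. Under \eqref{hyp}, no efficient algorithm can tell (ii) from (iii). We deduce in Section \ref{s:app} that no efficient algorithm approximates box-regular tensors of order $k\ge3$ by boundedly many cut tensors.

The parameters cannot be improved. With two variables per equation the algorithms of \cite{CCF,KB} apply, and for $\alpha=3$ the algorithm of \cite{FK} does. Gaussian elimination solves satisfiable instances, and every instance has value at least $1/2$. We do not know, however, whether the running time can be made polynomial; in particular, we do not prove NP-hardness.

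The closest earlier result is Khot's quasi-random PCP \cite{Kh}. It produces, in time $2^{O(n^\gamma)}$, a $k$-uniform hypergraph in which either some half of the vertices spans about a $2^{1-k}$ fraction of the edges, or every half spans about a $2^{-k}$ fraction. There $k$ is a large constant which grows as $\gamma\to0$. Theorem \ref{t:main} gives the same conclusion with $k=3$ and arbitrarily small error (Theorem \ref{t:pcp}). For $k=3$ a conclusion of this kind was previously derived from Feige's hypothesis on random 3SAT \cite{Fe}, which is an average-case assumption. The three-query tests of Holmerin and Khot \cite{HK} and of H\aa stad and Manokaran \cite{HM} bound the value of balanced assignments to homogeneous equations; they do not assert quasirandomness.

\subsection{Organization of the paper}

Section 2 collects standard tools. Section~3 contains the three ingredients of the reduction: an algebraic test, a decoding lemma, and a family of subspaces indexed by a tree, which is the main new construction. They are combined in Section 4. The consequences for hypergraphs, tensors and MAX-CSP are derived in Section 5.


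\section{Background material}

\subsection{Multilinear maps}

\begin{fact} \label{f:dist}
Let $T$ be a nonzero $i$-linear map from $A^i$ to a vector space.
\begin{enumerate}
\item[(a)] $T$ is nonzero on at least a $2^{-i}$ fraction of $A^i$.
\item[(b)] If $A'$ is a random subspace of $A$ of a given dimension at least $Ki$, where $K$ is a positive integer, then $T$ vanishes on $(A')^i$ with probability at most $(1-2^{-i})^K$.
\end{enumerate}
\end{fact}

For (a), choose the arguments one at a time. For (b), generate $A'$ by choosing $K$ independent random $i$-tuples and then a random subspace containing them.

We also need the following form of the linearity test of Blum, Luby and Rubinfeld \cite{BLR}. A map on $U^i$ is \emph{$\zeta$-additive} if, in each of the $i$ arguments, the additivity identity fails for at most a $\zeta$ fraction of the choices of the $i+1$ vectors involved.

\begin{prop} \label{p:blr}
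Let $U,Y$ be vector spaces. Every $\zeta$-additive map $G\colon U^i\to Y$ differs from some $i$-linear map on at most a $40^i\zeta$ fraction of $U^i$.
\end{prop}

\begin{proof}
For $i=1$ this holds with the bound $6\zeta$; see \cite{BLR} and \cite[Chapter 2]{Go}. For $i>1$ let $G'(u_2,\dots,u_i)\in\Hom(U,Y)$ be a linear map closest to $G(\cdot,u_2,\dots,u_i)$. Passing to $G'$ changes at most a $6\zeta$ fraction of the values of $G$, so the result is $19\zeta$-additive. Distinct linear maps differ on at least half of $U$. Hence $G'\colon U^{i-1}\to\Hom(U,Y)$ is $38\zeta$-additive, and induction gives the bound $(6+38\cdot 40^{i-1})\zeta\le 40^i\zeta$.
\end{proof}

\subsection{Unique solutions}

Satisfiability reduces to solving quadratic systems with no change in the number of solutions. The theorem of Valiant and Vazirani \cite{VV} therefore gives the following.

\begin{prop} \label{p:vv}
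Suppose that for every $\gamma>0$ a randomized algorithm decides in time $2^{O(n^\gamma)}$, with bounded error, whether a quadratic system with at most one solution has a solution. Then \eqref{hyp} is false.
\end{prop}

\subsection{Fourier expansion}

A real function on a vector space $V$ is written as $f(v)=\sum_{\tau\in V^*}\widehat f(\tau)(-1)^{\tau(v)}$. Besides Parseval's identity we use the following consequence of the Cauchy--Schwarz inequality:
\begin{equation} \label{e:triangle}
\sum_{x,y,z}|a_1(x,y)\,a_2(x,z)\,a_3(y,z)|\le \|a_1\|_{\ell_2}\|a_2\|_{\ell_2}\|a_3\|_{\ell_2}.
\end{equation}


\section{Preparatory Lemmas}

Throughout this section $0<\delta<1/2$ is fixed.

\subsection{A test for multilinear maps}

Given nonnegative integers $r_1,\dots,r_d$, we associate with every vector space $A$ the space
\[ E(A)=\bigoplus_{i=1}^d \ff^{r_i}\otimes A^{\otimes i}. \]
A functional $\tau\in E(A)^*$ is the same as a sequence of $i$-linear maps $\tau^i\colon A^i\to\ff^{r_i}$, $i\in[d]$. A linear map $\phi\colon A\to A'$ induces a linear map $E(A)\to E(A')$, which we also call $\phi$. Composition is written as juxtaposition. Thus, if $\tau\in E(A')^*$, then $\tau\phi\in E(A)^*$.

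\begin{defn} \label{d:test}
A \emph{test} consists of integers $m$, $s>d$ and $r_1,\dots,r_d$, together with a subspace $R_{\mathbf u}\subseteq \ff\times E(\ff^s)$ for every $\mathbf u\in U^s=\Hom(\ff^s,U)$, where $U=\ff^m$. A pair $(c,\lambda)\in\ff\times E(\ff^s)^*$ \emph{passes at} $\mathbf u$ if $cb+\lambda(\nu)=0$ for all $(b,\nu)\in R_{\mathbf u}$. For $c\in\ff$ and $T\in E(U)^*$ we set
\[ \acc(c,T)=\pp_{\mathbf u}\big((c,T\mathbf u)\text{ passes at }\mathbf u\big). \]
For a given $c$, the test is \emph{$c$-sound} if\, $\acc(c,T)\le\delta$ for all $T$ with $(c,T)\ne(0,0)$.
\end{defn}

In other words, a test picks $s$ random vectors and checks homogeneous linear equations in $c$ and in the values of $T^1,\dots,T^d$ on these vectors. The coefficients may depend on the vectors.

To construct a test we linearize $\calq$ by pseudo-moments (see, e.g., \cite{GRT}) and use the relation between rank and Hamming weight exploited in \cite{AK,BGLR}. Gaps around a unique solution also arise in bounded distance decoding; see \cite{KL}.

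Let $\calq$ be a quadratic system with at most one solution, and let $\Pi_i$ be the space of functions $\ff^n\to\ff$ of degree at most $i$. For $i\ge2$ let $\call_i$ consist of those $L\in\Pi_i^*$ which vanish on $Qf$ for all $Q\in\calq$ and $f\in\Pi_{i-2}$. We call $L$ \emph{honest} if it is evaluation at the solution of $\calq$, and we set
\[ \wt(L)=2^i\,\pp\big(L(a_1\cdots a_i)=1\big), \]
where $a_1,\dots,a_i$ are independent random elements of $\Pi_1$. If $L$ is honest, then $\wt(L)=1$.

\begin{lem} \label{l:weight}
If $L\in\call_i$ is neither zero nor honest, then $\wt(L)\ge i/2$.
\end{lem}

\begin{proof}
The products $a_1\cdots a_i$ span $\Pi_i$, so Fact \ref{f:dist} settles the case $i=2$. Let $i\ge3$, and for $a\in\Pi_1$ define $L_a\in\call_{i-1}$ by $L_a(f)=L(af)$.

We claim that the nonzero linear map $a\mapsto L_a$ has rank at least $2$. Otherwise its kernel is the kernel of some nonzero $\chi\in\Pi_1^*$. The symmetric form $L(a_1\cdots a_i)$ then vanishes whenever some $a_l$ lies in $\ker\chi$, so it equals $\chi(a_1)\cdots\chi(a_i)$. Take $a$ with $\chi(a)=1$. The identity $a^i=a\cdot1\cdots1$ gives $\chi(1)=1$. Hence $\chi$, and with it $L$, is evaluation at a point. This point is a solution because $L$ vanishes on $\calq$, a contradiction.

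Consequently $L_a$ is zero with probability at most $1/4$, and honest with probability at most $1/4$. In all other cases $\wt(L_a)\ge (i-1)/2\ge 1$ by induction. Therefore $\wt(L)=2\,\ave\wt(L_a)\ge 2\big(\frac14+\frac12\cdot\frac{i-1}2\big)=\frac i2$.
\end{proof}

\begin{lem} \label{l:test}
For every $0<\gamma<1$ there are integers $d,s$ and an algorithm with running time $2^{O(n^\gamma)}$ which receives
\begin{itemize}
\item[$\mathtt{INP}$:] a quadratic system $\calq$ in $n$ variables with at most one solution,
\end{itemize}
and returns
\begin{itemize}
\item[$\mathtt{OUT}$:] a $0$-sound test with parameters $d,s$ and $m,r_1,\dots,r_d=O(n^\gamma)$.
\end{itemize}
If $\calq$ has no solution, then the test is also $1$-sound. If $\calq$ has a solution, then $\acc(1,T)\ge1-\delta$ for some $T$.
\end{lem}

\begin{proof}
Set $k=\lceil2/\gamma\rceil$ and $m=\lceil(n+1)^{1/k}\rceil$, and fix a linear surjection $t\mapsto[t]$ from $U^{\otimes k}$ onto $\Pi_1$. Choose an integer $J\ge4$ with $\delta2^{J-1}\ge1$ and $e^{-\delta J/16}\le\delta$, and set $q=kJ$. Each $L\in\call_J$ defines a $q$-linear form $P_L$ on $U^q$ by
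\[ P_L(t_1\otimes\dots\otimes t_J)=L([t_1]\cdots[t_J]). \]
The space $\calc=\{(L(1),P_L):L\in\call_J\}$ is defined by at most $m^q+1\le m^{q+1}$ linear equations, which can be computed in polynomial time. Index them by $[m]^{q+1}$ and extend multilinearly. We obtain multilinear forms $H_0$ and $H$ such that $(c,P)\in\calc$ if and only if
\begin{equation} \label{e:parity}
\sum_{\mathbf e}H(\mathbf x,\mathbf e)P(\mathbf e)=cH_0(\mathbf x)\quad\text{for all }\mathbf x\in U^{q+1},
\end{equation}
where $\mathbf e$ runs over the $q$-tuples of standard basis vectors of $U$.

We verify \eqref{e:parity} through its partial sums, as in the sum-check protocol \cite{LFKN}. Set $d=3q-1$, $r_q=1$ and $r_{3q+1-2i}=m^2$ for $i\in[q]$; the other $r_i$ are zero. Thus $T\in E(U)^*$ consists of a $q$-linear form $P$ and multilinear maps $M_1,\dots,M_q$ whose values are $m\times m$ matrices. Consider the following identities in $\mathbf x\in U^{q+1}$ and $\mathbf y,\mathbf z\in U^q$, where $\mathbf y_{>i}=(y_{i+1},\dots,y_q)$:
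\begin{equation} \label{e:sumcheck}
\begin{aligned}
y_1^\top M_1(\mathbf x,\mathbf y_{>1},\mathbf z_{>1})\,z_1&=H(\mathbf x,\mathbf y)P(\mathbf z),\\
y_i^\top M_i(\mathbf x,\mathbf y_{>i},\mathbf z_{>i})\,z_i&=\tr M_{i-1}(\mathbf x,\mathbf y_{>i-1},\mathbf z_{>i-1})\qquad(2\le i\le q),\\
\tr M_q(\mathbf x)&=cH_0(\mathbf x).
\end{aligned}
\end{equation}
For a given $P$ the first $q$ identities have exactly one solution $M_1,\dots,M_q$, and for this solution the last identity is \eqref{e:parity}. So the solutions $(c,T)$ of \eqref{e:sumcheck} correspond linearly and bijectively to the elements $L\in\call_J$, with $c=L(1)$ and $P=P_L$.

Choose $J'$ with $J(1-2^{1-k})^{J'}\le2^{-J}$. The test performs two kinds of checks, each with fresh random vectors, and $s$ is the total number of vectors used.
\begin{enumerate}
\item[(1)] It checks each identity in \eqref{e:sumcheck} at $\lceil2^{3q+1}\ln(1/\delta)\rceil$ random points.
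\item[(2)] It checks $\lfloor\delta2^{J-1}\rfloor$ times that $P(t_1\otimes\dots\otimes t_J)=0$, where each $t_l$ is a sum of $J'$ independent tensors $u_1\otimes\dots\otimes u_k$ with random $u_1,\dots,u_k\in U$.
\end{enumerate}
The identities \eqref{e:sumcheck} are multilinear in at most $3q+1$ vectors. If $(c,T)$ violates one of them, then $\acc(c,T)\le\delta$ by Fact \ref{f:dist}.

Suppose instead that $(c,T)$ corresponds to some $L\ne0$. For a nonzero functional $\chi$ on $U^{\otimes k}$ we have
\[ 0\le \ave(-1)^{\chi(u_1\otimes\dots\otimes u_k)}=\pp\big(\chi(u_1\otimes\dots\otimes u_{k-1}\otimes\cdot\,)=0\big)\le1-2^{1-k}. \]
Replacing the $t_l$ one at a time by uniformly random tensors, we see that a check of kind (2) fails with probability within $2^{-J}$ of $2^{-J}\wt(L)$. If $L$ is honest, this probability is at most $2^{1-J}$, so $c=1$ and $\acc(1,T)\ge1-\delta$. Otherwise it is at least $2^{-J}J/4$ by Lemma \ref{l:weight}. There are at least $\delta 2^{J-2}$ such checks, so $\acc(c,T)\le e^{-\delta J/16}\le\delta$.
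\end{proof}

\subsection{A decoding lemma}

Fix a test and $c\in\ff$, and let $Z$ be a vector space with $\dim Z\ge s$. For $\phi\in\Hom(Z,U)$ and $\tau\in E(Z)^*$ set
\begin{equation} \label{e:beta}
\beta_c(\phi,\tau)=\pp_\kappa\big((c,\tau\kappa)\text{ passes at }\phi\kappa\big),
\end{equation}
where $\kappa\colon\ff^s\to Z$ is a random linear injection. We call $(\phi,\tau)$ \emph{good} if $\tau\ne0$ and $\beta_c(\phi,\tau)\ge2\delta$.

The next lemma says that, for a sound test, good pairs cannot be chosen consistently on small subspaces. Its proof conditions on a popular restriction, as in the analysis of direct product tests \cite{IKW}.

\begin{lem} \label{l:decode}
There are integers $b_0\le z_0$, depending only on $d,s,\delta$, with the following property. Suppose that the test is $c$-sound, $\dim B=b_0$ and $\dim Z\ge z_0$. Let $(\phi,\tau)$ have any distribution in which $\phi$ is uniform in $\Hom(Z,U)$, and let $j\colon B\to Z$ be an independent random linear injection. Then for every function $\Lambda\colon\Hom(B,U)\to E(B)^*$,
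\[ \pp\big((\phi,\tau)\text{ is good and }\tau j=\Lambda(\phi j)\big)\le\delta. \]
\end{lem}

\begin{proof}
For an integer $K$ set $b_0=Kd$, $z_0=b_0+Ks$,
\[ \zeta=\frac{d+1}{\delta\sqrt K}\quad\text{and}\quad \zeta'=d\,2^{d+1}(4\cdot40^d+2)\,\zeta. \]
We take $K$ so large that $2^{s-Ks}\le\zeta\le2^{-d-1}$ and $2\zeta+\zeta'<\delta$. Then for $i\le s$ at most a $\zeta$ fraction of the $i$-tuples in $Z$ are linearly dependent modulo a given $b_0$-dimensional subspace. The same bound holds among linearly independent tuples.

Suppose that the conclusion fails. Fix a basis $(e_l)$ of $Z$ and identify $B$ with the span of $e_1,\dots,e_{b_0}$. Replace $(\phi,\tau)$ by $(\phi g,\tau g)$ for an independent random $g\in\mathrm{GL}(Z)$. This preserves goodness and makes the distribution $\mathrm{GL}(Z)$-invariant. Since $g|_B$ is a random injection, the event
\[ \cale=\big\{(\phi,\tau)\text{ is good and }\tau|_{E(B)}=\Lambda(\psi)\big\},\quad\text{where }\psi=\phi|_B, \]
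has probability greater than $\delta$. For $i\le s$ write $\mathbf e_i=(e_{b_0+1},\dots,e_{b_0+i})$ and $\mathbf u_i=\phi\mathbf e_i\in U^i$.
\smallskip

\noindent\textsc{Step 1:} \textit{the event $\cale$ is almost independent of $\mathbf u_s$, given $\psi$.} Split the vectors $\phi(e_{b_0+1}),\dots,\phi(e_{z_0})$ into $K$ tuples $\mathbf u$ of length $s$. These tuples and $\psi$ are independent. Hence the $K$ variables $\pp(\cale\,|\,\psi,\mathbf u)-\pp(\cale\,|\,\psi)$ are orthogonal projections of $\mathbf 1_\cale$ onto mutually orthogonal subspaces. By symmetry they have the same norm, and so
\begin{equation} \label{e:step1}
\ave\,\big|\pp(\cale\,|\,\psi,\mathbf u_s)-\pp(\cale\,|\,\psi)\big|\le K^{-1/2}.
\end{equation}

\noindent\textsc{Step 2:} \textit{on $\cale$, the value $\tau^i(\mathbf e_i)$ is almost determined by $\psi$ and $\mathbf u_i$.} Fix $i\in[d]$. Take two copies of $(\phi,\tau)$ which share $(\psi,\mathbf u_i)$ and are conditionally independent given it. Their joint distribution is invariant under permutations of $e_1,\dots,e_{b_0+i}$. Consider $\mathbf e_i$ together with $K$ disjoint $i$-tuples from $e_1,\dots,e_{b_0}$. For each of these $K+1$ tuples, consider the event that the two copies of $\tau^i$ differ on it and on none of the others. These events are disjoint and equally likely. If both copies satisfy $\cale$, they agree on $E(B)$. Writing $\theta_y=\pp(\cale,\ \tau^i(\mathbf e_i)=y\,|\,\psi,\mathbf u_i)$, we conclude that
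\[ \ave\sum_{y\ne y'}\theta_y\theta_{y'}\le\frac1{K+1}. \]
Let $G^i_\psi(\mathbf u_i)$ be a value of $y$ which maximizes $\theta_y$. The last sum is at least $(\sum_y\theta_y-\max_y\theta_y)^2$, so
\begin{equation} \label{e:step2}
\pp\big(\cale,\ \tau^i(\mathbf e_i)\ne G^i_\psi(\mathbf u_i)\big)\le K^{-1/2}.
\end{equation}

\noindent\textsc{Step 3:} \textit{construction of a global functional.} The $d+1$ errors in \eqref{e:step1} and \eqref{e:step2} add up to less than $\zeta\,\pp(\cale)$. Fix a value of $\psi$ for which the corresponding conditional errors add up to less than $\zeta\,\pp(\cale\,|\,\psi)$, and let $\pp^*$ be the distribution conditioned on this value and on $\cale$. Under $\pp^*$, the tuple $\mathbf u_s$ is within $\zeta$ of uniform in total variation, and $\tau^i(\mathbf e_i)=G^i_\psi(\mathbf u_i)$ with probability at least $1-\zeta$. Moreover, $\pp^*$ is invariant under the automorphisms of $Z$ which fix $B$ pointwise. These act transitively on the $i$-tuples that are independent modulo $B$, so $\mathbf e_i$ may be replaced by any such tuple.

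An additivity identity formed from $\mathbf e_{i+1}$ involves three such tuples, and $\tau^i$ satisfies it. Since $i+1\le s$, it follows that $G^i_\psi$ is $4\zeta$-additive. Proposition \ref{p:blr} gives an $i$-linear map $T^i$ with
\[ \pp^*\big(\tau^i(\mathbf z)\ne T^i(\phi\mathbf z)\big)\le(4\cdot40^d+2)\,\zeta \]
for every $\mathbf z\in Z^i$ independent modulo $B$. Distinct $i$-linear maps differ on at least a $2^{-d}-\zeta\ge2^{-d-1}$ fraction of these tuples. So $T=(T^1,\dots,T^d)$ satisfies $\pp^*(\tau\ne T\phi)\le\zeta'$.

Under $\pp^*$ the pair $(\phi,\tau)$ is always good. In particular $T\ne0$. Viewing $\mathbf e_s$ as an injection $\ff^s\to Z$ and using the invariance again, we also find that $(c,\tau\mathbf e_s)$ passes at $\mathbf u_s$ with probability at least $2\delta-\zeta$. Hence $\acc(c,T)\ge2\delta-2\zeta-\zeta'>\delta$, which contradicts $c$-soundness.
\end{proof}

\subsection{Subspaces indexed by a tree} \label{s:tree}

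Our equations will come from relations $v_1+v_2+v_3=0$, where $v_i\in E(A_i)$ for three subspaces $A_1,A_2,A_3$ of a common space. Quasirandomness requires the $A_i$ to be different. But in general $E(A_3)$ is then not contained in $E(A_1)+E(A_2)$, so $v_3$ cannot be uniform and may reveal $A_1$ and $A_2$. We resolve this by discarding some monomials from each $E(A_i)$. Discarding a monomial from two of the spaces forces us to discard it from the third, and a tree keeps track of this process.

Fix an integer $D\ge3$. Let $\tree$ be the connected system of points and lines, without cycles, in which every line has $D$ points and every point lies on $D$ lines. The distance between two points is the number of lines on the path joining them, and $\calb(x)$ is the set of points at distance at most $d$ from $x$. For a line $\ell$ through $x$, the \emph{branch} $\br(x,\ell)$ is the set of points $w\ne x$ such that the path from $x$ to $w$ starts with $\ell$. The \emph{closure} $\overline S$ of a set of points is the smallest superset of $S$ which contains every line that it meets in at least two points.

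\begin{lem} \label{l:closure}
Let $S$ be a set of at most $d$ points.
\begin{enumerate}
\item[(a)] If $x\in\overline S$, then $x\in\overline{S\cap\calb(x)}$.
\item[(b)] If $S$ is disjoint from a branch, then so is $\overline S$.
\end{enumerate}
\end{lem}

\begin{proof}
Build $\overline S$ from $S$ by adding one line at a time, each having two points in the current set. Consider the connected components with respect to the lines added so far. As there are no cycles, every new line merges at least two components, so at most $d-1$ lines are added. The final component of $x$ therefore lies in $\calb(x)$. It also lies in the closure of its intersection with $S$, which proves (a). For (b), note that a line which meets a branch has at most one point outside it.
\end{proof}

Fix a point $o$, a line $\ell$, an integer $t$ with $2^t\ge D^{2d+1}$, and a vector space $Z^+$ with $\dim Z^+\ge d2^dD$. For every point $w$ let $Y_w$ be a copy of $\ff^t$. Put $\calb^+=\bigcup_{x\in\ell}\calb(x)$ and, for $x\in\ell$,
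\[ Z_x=Z^+\oplus\bigoplus_{w\in\calb^+\setminus\calb(x)}Y_w. \]
These spaces have the same dimension. Let $Z$ be a space of this dimension, and set
\[ A=Z\oplus\bigoplus_{w\in\calb(o)\setminus\{o\}}Y_w\qquad\text{and}\qquad A^+=Z^+\oplus\bigoplus_{w\in\calb^+}Y_w. \]

A \emph{chart} is a triple $\iota=(x,\pi,g)$, where $x\in\ell$ is its \emph{center}, $\pi\colon\calb(o)\to\calb(x)$ is the restriction of an automorphism of $\tree$ taking $o$ to $x$, and $g\colon Z\to Z_x$ is a linear isomorphism. We identify the chart with the linear injection $A\to A^+$ which equals $g$ on $Z$ and maps each $Y_w$ identically onto $Y_{\pi w}$. Its image is the sum of all summands of $A^+$ other than $Y_x$. In a random chart, the line through $o$ that is sent to $\ell$ is uniform among the $D$ possibilities.

Expanding the tensor powers gives $E(A)=\bigoplus_{|S|\le d}E_S(A)$, where $E_S(A)$ collects the summands in which $Y_w$ occurs as a factor exactly for the points $w\in S$. In particular $E_\emptyset(A)=E(Z)$. We decompose $E(A^+)$ in the same way and define
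\[ V=\bigoplus_{S:\,o\notin\overline S}E_S(A),\qquad V_x=\bigoplus_{S:\,x\notin\overline S}E_S(A^+),\qquad V_\ell=\bigcap_{x\in\ell}V_x. \]
Then $E(Z)\subseteq V$ and $E(Z^+)\subseteq V_\ell$. A chart maps $E_S(A)$ onto the sum of the spaces $E_{S'}(A^+)$ with $S'\cap\calb(x)=\pi S$. So Lemma \ref{l:closure}(a) gives
\begin{equation} \label{e:chart}
\iota V=V_x\quad\text{for every chart $\iota$ with center $x$}.
\end{equation}
A closure contains none, one or all of three distinct points $x_1,x_2,x_3\in\ell$. Hence there is a direct sum $W\oplus W_{12}\oplus W_{13}\oplus W_{23}$, with $W\supseteq V_\ell$, such that
\begin{equation} \label{e:three}
\begin{gathered}
V_{x_1}=W\oplus W_{12}\oplus W_{13},\qquad V_{x_2}=W\oplus W_{12}\oplus W_{23},\\
V_{x_3}=W\oplus W_{13}\oplus W_{23}.
\end{gathered}
\end{equation}

Given charts $\iota_1,\iota_2$, we say that $\tau_1,\tau_2\in V^*$ \emph{agree} if $\tau_1\iota_1^{-1}=\tau_2\iota_2^{-1}$ on $V_\ell$. The \emph{depth} of a nonzero $\tau\in V^*$ is
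\[ h(\tau)=\max\{\dist(o,S): o\notin\overline S\text{ and }\tau\ne0\text{ on }E_S(A)\}, \]
with the convention $\dist(o,\emptyset)=d+1$. Thus $h(\tau)=d+1$ exactly when $\tau$ is nonzero on $E(Z)$. The test will see only $E(Z)$, and the next lemma disposes of the functionals that vanish there.

\begin{lem} \label{l:depth}
Fix a nonzero $\tau_1\in V^*$, and let $\iota_1,\iota_2$ be independent random charts. With probability at least $1-(d+2)/D$, every $\tau_2$ which agrees with $\tau_1$ is nonzero and satisfies $h(\tau_2)\ge\min\{h(\tau_1)+1,d+1\}$.
\end{lem}

\begin{proof}
Write $\iota_i=(x_i,\pi_i,g_i)$. Let $S$ attain the maximum in $h(\tau_1)$, and choose a pure tensor $v$ in one of the summands of $E_S(A)$ with $\tau_1(v)=1$. As a function of those factors of $v$ that lie in $Z$, the value $\tau_1(v)$ is a nonzero multilinear form. Also, $g_1^{-1}Z^+$ is a random subspace of $Z$ of dimension at least $d2^dD$. By Fact \ref{f:dist}(b), except with probability $e^{-D}\le1/D$ we can choose these factors in $g_1^{-1}Z^+$ and keep $\tau_1(v)=1$. Then $\iota_1v\in E_{S'}(A^+)$, where $S'=\pi_1S$.

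Except with probability $(d+1)/D$, we have $x_2\ne x_1$ and $S'\cap\br(x_1,\ell)=\emptyset$. Since $x_1\notin\overline{S'}$, Lemma \ref{l:closure}(b) then shows that $\overline{S'}$ misses $\ell$. So $\iota_1v\in V_\ell$, and any $\tau_2$ which agrees with $\tau_1$ takes the value $1$ at $\iota_2^{-1}\iota_1v$. This vector lies in $E_{S''}(A)$, where $\pi_2S''=S'\cap\calb(x_2)$. Every point of $S'$ is one step farther from $x_2$ than from $x_1$, and the bound on $h(\tau_2)$ follows.
\end{proof}

The last lemma shows that passing from one chart to another mixes rapidly, even when a subspace is held fixed.

\begin{lem} \label{l:mix}
Let $B$ be a subspace of $Z^+$, and for a chart $\iota=(x,\pi,g)$ set $j_\iota=g^{-1}|_B\colon B\to Z$. Let $\Phi\in\Hom(A^+,U)$ and $\iota$ be random and independent. Then every real random variable of the form $X=f(\Phi\iota,j_\iota)$ satisfies
\[ \big\|\ave(X\,|\,\Phi)-\ave\big(X\,\big|\,\Phi|_B\big)\big\|_{L_2}^2\le\frac3{\sqrt D}\,\|X\|_{L_2}^2. \]
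\end{lem}

\begin{proof}
The characters of $\Hom(A,U)=(A^*)^m$ are indexed by $\xi\in A^m$, and they satisfy $\chi_\xi(\Phi\iota)=\chi_{\iota\xi}(\Phi)$. Write $f(\cdot,j)=\sum_\xi\widehat f(\xi,j)\chi_\xi$. Then
\[ \ave(X\,|\,\Phi)=\ave_\iota\sum_\xi\widehat f(\xi,j_\iota)\chi_{\iota\xi}(\Phi)\quad\text{and}\quad\|X\|_{L_2}^2=\ave_\iota\sum_\xi\widehat f(\xi,j_\iota)^2. \]
Conditioning on $\Phi|_B$ retains exactly the terms with $\iota\xi\in B^m$. So the quantity to be estimated is
\begin{equation} \label{e:mix}
\ave_{\iota_1,\iota_2}\sum_{\xi,\xi':\ \iota_1\xi=\iota_2\xi'\notin B^m}\widehat f(\xi,j_1)\,\widehat f(\xi',j_2),
\end{equation}
where the charts $\iota_i=(x_i,\pi_i,g_i)$ are independent and $j_i=j_{\iota_i}$.

Let $\xi_Z\in Z^m$ and $\xi_w\in Y_w^m$ denote the components of $\xi$. For $i\in[d]$ call $\xi$ \emph{$i$-surrounded} if there is a line $\ell_0$ through $o$ such that $\xi_w\ne0$ for all $w\notin\br(o,\ell_0)$ at distance $i$ from $o$. When $\xi\notin(jB)^m$, define $\lev(\xi,j)$ by the first rule that applies:
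\begin{enumerate}
\item[(1)] it is $2d+2-i$, if $\xi$ is $i$-surrounded and $i$ is least with this property;
\item[(2)] it is $d+1$, if $\xi_Z\notin(jB)^m$;
\item[(3)] it is $\max\{\dist(o,w):\xi_w\ne0\}$, which is at most $d$.
\end{enumerate}
Fix $j_1$ and $\xi\notin(j_1B)^m$. We claim that, with conditional probability at least $1-2/D$, any $\xi'$ with $\iota_2\xi'=\iota_1\xi$ has $\lev(\xi',j_2)>\lev(\xi,j_1)$. Conditioning on $j_1$ does not affect the distribution of $x_1,\pi_1,\iota_2$. We discard the event $x_1=x_2$, which has probability $1/D$, and follow the three rules.
\smallskip

\noindent\textsc{Case 1.} With probability $1-1/D$ we have $\pi_1\ell_0\ne\ell$. Then $\iota_1\xi$ has nonzero components at all points of $\br(x_1,\ell)$ at distance $i$ from $x_1$. If $i=1$, these include $x_2$, so $\xi'$ does not exist. If $i>1$, they include all points outside $\br(x_2,\ell)$ at distance $i-1$ from $x_2$, so $\xi'$ is $(i-1)$-surrounded.
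\smallskip

\noindent\textsc{Case 2.} Some coordinate $z$ of $\xi_Z$ is not in $j_1B$, and $g_1z$ is uniform in $Z_{x_1}\setminus B$. There are fewer than $D^{2d}$ points outside $\br(x_2,\ell)$ at distance $d$ from $x_2$, and they all lie in $\calb^+\setminus\calb(x_1)$. At each of them the component of $g_1z$ vanishes with probability at most $2^{-t}$. So with probability at least $1-1/D$, any $\xi'$ is $d$-surrounded.
\smallskip

\noindent\textsc{Case 3.} Let $w$ attain the maximum. With probability $1-1/D$ we have $\pi_1w\notin\br(x_1,\ell)$, so that $\dist(x_2,\pi_1w)=\dist(o,w)+1$. If this distance is at most $d$, then $\xi'$ has a nonzero component at this distance from $o$. Otherwise $\xi'_Z\notin(j_2B)^m$. In both situations the level increases.
\smallskip

This proves the claim. By symmetry, \eqref{e:mix} is at most twice the expected sum of the absolute values of the terms with $\lev(\xi',j_2)\le\lev(\xi,j_1)$. For fixed charts each of $\xi,\xi'$ determines the other. The Cauchy--Schwarz inequality and the claim therefore bound \eqref{e:mix} by $2\sqrt{2/D}\,\|X\|_{L_2}^2$.
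\end{proof}


\section{Proof of Theorem \ref{t:main}}

We first describe a random equation on a set $\Omega$ of variables, and analyze it by Fourier expansion in the manner of \cite{Ha}. As in the low-degree long code \cite{BGHMRS}, the variables are indexed by tensors of bounded degree. The instance $\Psi$ is then obtained by sampling.

\begin{proof}[Proof of Theorem \ref{t:main}]
Set $\delta=(\ee/100)^2$ and apply Lemma \ref{l:test} to $\calq$. Let $b_0,z_0$ be as in Lemma \ref{l:decode}, and choose $D$ with
\[ \frac{d+2}D\le\delta\quad\text{and}\quad\frac3{\sqrt D}\le\delta. \]
Carry out the construction of Section \ref{s:tree} with $\dim Z^+=\max\{z_0,d2^dD\}$. The dimensions of $A$ and $A^+$ do not depend on $n$. The set of variables is
\[ \Omega=\Hom(A,U)\times V, \]
and a random equation is generated as follows.
\begin{enumerate}
\item[(1)] Choose a random $\Phi\in\Hom(A^+,U)$ and, independently, three random charts $\iota_1,\iota_2,\iota_3$ conditioned to have distinct centers $x_1,x_2,x_3$. Set $\phi_i=\Phi\iota_i$.
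\item[(2)] Choose a random solution $(v_1,v_2,v_3)\in V^3$ of $\iota_1v_1+\iota_2v_2+\iota_3v_3=0$.
\item[(3)] Independently for each $i$, choose a random linear injection $\kappa_i\colon\ff^s\to Z$ and a random $(b_i,\nu_i)\in R_{\phi_i\kappa_i}$.
\item[(4)] The equation states that the three variables $\omega_i=(\phi_i,v_i+\kappa_i\nu_i)$ have sum $b=b_1+b_2+b_3$.
\end{enumerate}
This distribution is symmetric in $\omega_1,\omega_2,\omega_3$, and it can be written down in time $2^{O(n^\gamma)}$. Since charts are injective, each $\phi_i$ on its own is uniform and independent of $(\iota_1,\iota_2,\iota_3)$.
\medskip

\noindent\textit{Completeness.} Suppose that $\acc(1,T)\ge1-\delta$, and give the variable $(\phi,v)$ the value $T(\phi v)$. By (2), the three values add up to $\sum_iT(\phi_i\kappa_i\nu_i)$. Each $\phi_i\kappa_i$ is uniform in $U^s$, so the $i$-th term equals $b_i$ with probability at least $1-\delta$. Thus the equation holds with probability at least $1-3\delta$.
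\medskip

\noindent\textit{Soundness and quasirandomness.} Let $c\in\{0,1\}$ and suppose that the test is $c$-sound. We prove that all $f_1,f_2,f_3\colon\Omega\to[-1,1]$ satisfy
\begin{equation} \label{e:key}
\Big|\ave\Big[(-1)^{cb}\prod_{i=1}^3f_i(\omega_i)\Big]-(1-c)\prod_{i=1}^3\int f_i\Big|\le17\sqrt\delta.
\end{equation}
Set $f_i'(\phi,v)=\ave\,(-1)^{cb'}f_i(\phi,v+\kappa\nu)$, with $\kappa$ and $(b',\nu)\in R_{\phi\kappa}$ chosen as in (3). Taking Fourier coefficients in $v$, we have
\begin{equation} \label{e:mult}
\widehat{f_i'}(\phi,\tau)=\beta_c(\phi,\tau)\,\widehat{f_i}(\phi,\tau)\qquad(\tau\in V^*).
\end{equation}
Here and below, $\beta_c$ and the word ``good'' refer to the restrictions of $\phi$ and $\tau$ to $Z$ and $E(Z)$. By \eqref{e:chart}, the expectation in \eqref{e:key} equals
\begin{equation} \label{e:fourier}
\ave_{\Phi,\iota_1,\iota_2,\iota_3}\sum_\sigma\prod_{i=1}^3\widehat{f_i'}(\phi_i,\sigma\iota_i),
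\end{equation}
where $\sigma$ runs over the functionals on $V_{x_1}+V_{x_2}+V_{x_3}$.

Consider first the term $\sigma=0$, and put $a_i(\phi)=\widehat{f_i'}(\phi,0)\in[-1,1]$. Dropping the condition that the centers be distinct changes this term by at most $6/D\le2\delta$. The three factors are then independent given $\Phi$. By Lemma \ref{l:mix} with $B=\{0\}$, the conditional expectation of the $i$-th factor is within $\sqrt\delta$ of $\int a_i$ in $L_2$. If $c=0$, then $\int a_i=\int f_i$. If $c=1$, then $|\int a_i|\le\acc(1,0)\le\delta$. So the term $\sigma=0$ is within $6\sqrt\delta$ of $(1-c)\prod_i\int f_i$.

If $\sigma\ne0$, then \eqref{e:three} shows that either $\sigma\iota_1\ne0$, or $\sigma\iota_1=0$ and $\sigma\iota_2\ne0$. In each of these two ranges, fix $\sigma|_W$ and apply \eqref{e:triangle} to the sum over the restrictions of $\sigma$ to $W_{12},W_{13},W_{23}$. Then apply the Cauchy--Schwarz inequality to the sum over $\sigma|_W$, and Parseval's identity to $f_3'$. Since $W\supseteq V_\ell$, the terms with $\sigma\ne0$ contribute at most $2\sqrt\Sigma$ in absolute value to \eqref{e:fourier}, where
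\[ \Sigma=\ave\sum_{\substack{\tau_1,\tau_2\text{ agree}\\(\tau_1,\tau_2)\ne(0,0)}}\widehat{f_1'}(\phi_1,\tau_1)^2\,\widehat{f_2'}(\phi_2,\tau_2)^2. \]
It suffices to show that $\Sigma\le28\delta$.

For every $\phi$ choose a probability measure $\mu_\phi$ on $V^*$ with
\[ \mu_\phi(\tau)\ge\tfrac12\big(\widehat{f_1}(\phi,\tau)^2+\widehat{f_2}(\phi,\tau)^2\big). \]
From now on let $\Phi,\iota_1,\iota_2$ be independent, and draw $\tau_1,\tau_2$ independently from $\mu_{\phi_1},\mu_{\phi_2}$. Let $\cale$ be the event that $\tau_1,\tau_2$ agree and are not both zero. Allowing $x_1=x_2$ changes the distribution by at most $1/D\le\delta$ in total variation. So \eqref{e:mult} gives
\[ \Sigma\le4\big(\delta+\ave\big[\mathbf 1_\cale\,\beta_c(\phi_1,\tau_1)\,\beta_c(\phi_2,\tau_2)\big]\big). \]
Each $\tau_i$ on its own is independent of $(\iota_1,\iota_2)$, so Lemma \ref{l:depth} applies in both directions. Outside an event of probability $2\delta$, the event $\cale$ therefore implies that $\tau_1$ and $\tau_2$ are nonzero and
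\[ h(\tau_2)\ge\min\{h(\tau_1)+1,d+1\},\qquad h(\tau_1)\ge\min\{h(\tau_2)+1,d+1\}. \]
This forces $h(\tau_1)=h(\tau_2)=d+1$, that is, both are nonzero on $E(Z)$. In that case either both pairs $(\phi_i,\tau_i)$ are good, or the product of the two values of $\beta_c$ is less than $2\delta$. Hence
\begin{equation} \label{e:sigma}
\Sigma\le4\big(5\delta+\pp(\cale\text{ holds and both pairs are good})\big).
\end{equation}

Fix a subspace $B\subseteq Z^+$ of dimension $b_0$, and set $\psi=\Phi|_B$ and $j_i=j_{\iota_i}$. Since $E(B)\subseteq V_\ell$, the event $\cale$ implies $\tau_1j_1=\tau_2j_2$. For $\lambda\in E(B)^*$ let
\[ X_\lambda=\pp\big((\phi_1,\tau_1)\text{ is good and }\tau_1j_1=\lambda\ \big|\ \phi_1,j_1\big), \]
so that $\sum_\lambda X_\lambda\le1$. The pairs $(\iota_1,\tau_1)$ and $(\iota_2,\tau_2)$ are independent and identically distributed given $\Phi$. By Lemma \ref{l:mix}, the probability in \eqref{e:sigma} is thus at most
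\[ \sum_\lambda\|\ave(X_\lambda\,|\,\Phi)\|_{L_2}^2\le\sum_\lambda\|\ave(X_\lambda\,|\,\psi)\|_{L_2}^2+\delta\le\ave\max_\lambda\ave(X_\lambda\,|\,\psi)+\delta. \]
Let $\Lambda(\psi)$ attain the maximum. The injection $j_1$ is uniform and independent of $(\phi_1,\tau_1)$, and $\psi=\phi_1j_1$. So Lemma \ref{l:decode} bounds the last expectation by $\delta$. We obtain $\Sigma\le28\delta$, and \eqref{e:key} is proved.
\medskip

\noindent\textit{Sampling.} Let $K$ be a sufficiently large constant depending only on $\delta$. Choose an integer $M\ge1/\delta$, polynomially bounded in $|\Omega|$, such that $N=M|\Omega|$ satisfies $2KN^{\alpha-3}|\Omega|^3\le1$. Let $\rho$ be a power of $2$ between $KN^{\alpha-3}$ and $2KN^{\alpha-3}$, and identify $[N]$ with $\Omega\times[M]$. Independently for each $3$-element subset of $[N]$, whose elements have first coordinates $w_1,w_2,w_3\in\Omega$, we place at most one equation on it. We choose the equation with right-hand side $b'\in\ff$ with probability\footnote{With fair coins these probabilities can be realized up to a total error of $0.01$.}
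\[ \rho\,|\Omega|^3\ \pp\big((\omega_1,\omega_2,\omega_3,b)=(w_1,w_2,w_3,b')\big). \]
This defines $\Psi$.

For $c\in\{0,1\}$ and $f_1,f_2,f_3\colon[N]\to[-1,1]$ set
\[ I_c(f_1,f_2,f_3)=\rho^{-1}\int F^c_\Psi\cdot(f_1\otimes f_2\otimes f_3), \]
and let $\bar f_i\colon\Omega\to[-1,1]$ be the average of $f_i$ over $[M]$. The mean of $I_c$ differs from $\ave[(-1)^{cb}\prod_i\bar f_i(\omega_i)]$ only because of triples with a repeated element, hence by at most $3/M\le 3\delta$. Moreover, $\rho N^3I_c$ is a sum of independent variables bounded by $6$, with total variance at most $6\rho N^3$. By Bernstein's inequality, $I_c$ deviates from its mean by more than $\delta$ with probability at most $2\exp(-\Omega(\delta^2KN))$. We take a union bound over $c$ and the $8^N$ triples of $\pm1$-valued functions, and extend to all triples by multilinearity. With probability at least $0.99$,
\begin{equation} \label{e:sample}
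\Big|I_c(f_1,f_2,f_3)-\ave\Big[(-1)^{cb}\prod_{i=1}^3\bar f_i(\omega_i)\Big]\Big|\le4\delta\quad\text{for all }c,f_1,f_2,f_3.
\end{equation}

Assume \eqref{e:sample}. The test is always $0$-sound, so \eqref{e:key} gives
\[ \Big|I_0(f_1,f_2,f_3)-\prod_{i=1}^3\int f_i\Big|\le21\sqrt\delta=0.21\,\ee. \]
Taking $f_i=1$ shows that $\|F^0_\Psi\|_{L_1}$ is within $0.21\,\ee\rho$ of $\rho$. Hence there are $\Theta_\ee(N^\alpha)$ equations, and taking indicator functions gives (i).

An assignment, written as a function $f\colon[N]\to\{-1,1\}$, satisfies the fraction
\[ \frac12+\frac{I_1(f,f,f)}{2\,I_0(1,1,1)} \]
of the equations. If $\calq$ has a solution, the assignment from the completeness part has $I_1(f,f,f)\ge1-10\delta$, and (ii) follows. If $\calq$ has no solution, the test is $1$-sound. Then $|I_1(f_1,f_2,f_3)|\le0.21\,\ee$ for all $f_1,f_2,f_3$, which gives both statements in (iii).
\end{proof}


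\section{Applications} \label{s:app}

Throughout this section we assume \eqref{hyp}. For fixed $\ee$ and $\alpha$, no efficient algorithm distinguishes the instances satisfying (i) and (ii) of Theorem \ref{t:main} from those satisfying (i) and (iii). Indeed, an algorithm with running time $2^{(\log N)^a}$ would decide $\calq$ in time $2^{O(n^{a\gamma})}$ for every $\gamma>0$, contrary to Proposition \ref{p:vv}.

\subsection{Recognizing quasirandom hypergraphs}

\begin{thm} \label{t:pcp}
Let $\ee>0$, $C>2$ and $0<\eta\le1$. No efficient algorithm distinguishes the following two cases for a $3$-uniform hypergraph whose adjacency tensor is $(C,\eta,\infty)$-box-regular.
\begin{enumerate}
\item[(a)] Some set of half of the vertices contains at least a $\frac14-\ee$ fraction of the edges.
\item[(b)] The hypergraph is $\ee$-quasirandom. In particular, every set of half of the vertices contains at most a $\frac18+\ee$ fraction of the edges.
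\end{enumerate}
\end{thm}

\begin{proof}
Let $\Psi$ be given by Theorem \ref{t:main} with a parameter $\ee'$ which is at most $\ee/2$ and at most $(C/2-1)\eta^3$. Form a hypergraph on $[N]\times\ff$. For each equation $x_i+x_j+x_l=b_e$ it has the four edges $\{(i,a_1),(j,a_2),(l,a_3)\}$ with $a_1+a_2+a_3=b_e$. Its adjacency tensor is
\[ F=\tfrac12\big(F^0_\Psi+(-1)^{a_1+a_2+a_3}F^1_\Psi\big), \]
and it has density $\rho=\|F^0_\Psi\|_{L_1}/2$. Let $S=S_1\times S_2\times S_3$ be a box of measure $\mu$. Set $f_r(i)=\ave_a\mathbf 1_{S_r}(i,a)$ and $g_r(i)=\ave_a(-1)^a\mathbf 1_{S_r}(i,a)$ for $r=1,2,3$. Then
\[ \int_SF=\frac12\int F^0_\Psi\cdot(f_1\otimes f_2\otimes f_3)+\frac12\int F^1_\Psi\cdot(g_1\otimes g_2\otimes g_3). \]
Since $0\le f_r\le1$, part (i) of Theorem \ref{t:main} shows that the first term is within $\ee'\rho$ of $\mu\rho$. Since $|g_r|\le f_r$, the second term is at most the first in absolute value. Hence $\int_SF\le2\rho(\mu+\ee')\le C\rho\mu$ whenever $\mu\ge\eta^3$, and $F$ is $(C,\eta,\infty)$-box-regular.

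In case (ii), the graph of an optimal assignment is a set as in (a). In case (iii), split each $g_r$ into its positive and negative parts, which take values in $[0,1/2]$. The second term is then seen to be at most $\ee'\rho$ in absolute value, and (b) follows.
\end{proof}

\subsection{Tensor approximation algorithms}

For $k=2$ the following task can be done in polynomial time, with any constant in place of $1/20$, once $\eta$ is small enough and $r$ is large enough \cite{CCF,KB}.

\begin{thm} \label{t:tensor}
Let $k\ge3$, $C>2$, $0<\eta\le1$ and $1<p\le\infty$, and let $r$ be a positive integer. There is no efficient algorithm which receives
\begin{itemize}
\item[$\mathtt{INP}$:] a $(C,\eta,p)$-box-regular tensor $F\colon[N]^k\to\{0,1\}$,
\end{itemize}
and returns
\begin{itemize}
\item[$\mathtt{OUT}$:] cut tensors $G_1,\dots,G_r$ with $\big\|F-\sum_{i=1}^rG_i\big\|_\square\le\frac1{20}\|F\|_\square$.
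\end{itemize}
\end{thm}

\begin{proof}
We may assume that $p=\infty$. We may also assume that $k=3$, since adding coordinates on which $F$ does not depend preserves $(C,\eta,\infty)$-box-regularity, and an approximation can be averaged over these coordinates.

Apply the algorithm to the adjacency tensor $F$ in Theorem \ref{t:pcp}, with $\ee=1/100$, and set $G=\sum_iG_i-\|F\|_{L_1}$. In each coordinate the sides of the $G_i$ generate an algebra with at most $2^r$ atoms. The cut norm of $G$ is attained on a box whose sides are unions of atoms, so it can be computed. In case (a) it is at least $(\frac18-\frac1{100}-\frac1{20})\|F\|_\square=0.065\,\|F\|_\square$. In case (b) it is at most $0.06\,\|F\|_\square$. This contradicts Theorem \ref{t:pcp}.
\end{proof}

The obstruction is purely computational. In both cases the tensor built in the proof of Theorem \ref{t:pcp} is within $O(\ee')\|F\|_\square$ of a sum of at most four cut tensors, as its formula shows. Theorem \ref{t:tensor} also means that the flattening hypothesis in the tensor results of \cite{CCF,KB} cannot be relaxed to box-regularity.

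\subsection{MAX-CSP on quasirandom hypergraphs}

\begin{thm} \label{t:csp}
Let $\ee>0$ and let $1\le\alpha<3$ be rational. Consider instances with $N$ variables and $\Theta_\ee(N^\alpha)$ constraints whose hypergraph is $\ee$-quasirandom. No efficient algorithm distinguishes
\begin{enumerate}
\item[(a)] MAX-3XOR instances of value at least $1-\ee$ from those of value at most $\frac12+\ee$, or
\item[(b)] MAX-3SAT instances of value at least $1-\ee$ from those of value at most $\frac78+\ee$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (a) was shown at the start of this section. For (b), replace each equation by the four clauses which exclude its violating assignments. The hypergraph stays the same. An assignment satisfying a fraction $v$ of the equations satisfies a fraction $(3+v)/4$ of the clauses.
\end{proof}


\end{document}
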